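\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Fb}{\bar{F}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\DR}{\operatorname{DR}}
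\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\chh}{\widehat{\ch}}
\newcommand{\Tdh}{\widehat{\Td}}
\newcommand{\CHh}{\widehat{\CH}}
\newcommand{\hdr}{H_{\mathrm{dR}}}
\newcommand{\pair}[1]{\left\langle #1\right\rangle}
\newcommand{\nekovar}{Nekov\'a\v r}
\newcommand{\isom}{\cong}

\begin{document}
\title{$p$-adic Arakelov theory in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 14G40; Secondary 14C40, 14F30, 11S80}
\keywords{Arakelov theory, $p$-adic height pairings, $p$-adic Green currents, Riemann-Roch theorem}

\begin{abstract}
We extend Besser's $p$-adic Arakelov theory from arithmetic surfaces to regular projective arithmetic varieties of any dimension, with no condition on the reduction at $p$. We construct arithmetic Chow rings with a $\Q_p$-valued degree, whose local terms at $p$ extend \nekovar's height pairing. We show that the axioms for the Faltings volume, restated with hypersurfaces in place of points, determine a unique metric on the determinant of cohomology of a metrized vector bundle, and more generally on its direct image under any morphism. For these metrics we prove the Grothendieck-Riemann-Roch formula in all degrees. Besser's Riemann-Roch theorem is the case of a line bundle on a surface.
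\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove a $p$-adic analogue of the arithmetic Riemann-Roch theorem of Gillet and Soul\'e \cite{GS92}, for vector bundles of any rank on arithmetic varieties of any dimension.

For an arithmetic surface $\XX$ whose generic fiber has positive genus, Besser \cite{Bes05} constructed a $\Q_p$-valued intersection pairing extending the height pairing of Coleman and Gross \cite{CG89}. Following Faltings \cite{Fal84}, he defined up to a constant a metric on the determinant of cohomology of an admissible line bundle, and he proved \cite[Theorem~10.6]{Bes05} that
\begin{equation}\label{besserRR}
 \chi(\bar L)-\chi(\O_\XX)=\tfrac12\,\bar L\cdot(\bar L-\bar\omega_\XX)\;.
\end{equation}
Here we attach a ring $\CHh^*(\XX)$ to any regular projective arithmetic variety with certain auxiliary data at $p$. Such data always exist. For any morphism $f:\XX\to\cS$ of these varieties and any metrized vector bundle $\bar E$ we prove (Theorem~\ref{GRR})
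\begin{equation}\label{mainRR}
 \chh(f_!\bar E)=f_*\bigl(\chh(\bar E)\,\Tdh(\bar T_f)\bigr)\quad\text{in }\CHh^*(\cS)\;,
\end{equation}
where $f_!\bar E$ is $Rf_*E$ with a metric characterized by local axioms. When $\cS$ is the spectrum of a ring of integers this is a formula in $\Q_p$ for $\chi(\bar E)$ itself. It gives back \eqref{besserRR}, with Besser's pairing and volume, for each of his Green functions.

As in \cite{Bes05}, the intersection numbers are $p$-adic, so the subject is distinct from real valued Arakelov theory at finite places. In higher dimension two kinds of $p$-adic intersection numbers are closest to ours. \nekovar\ \cite{Nek93} defined a height pairing for homologically trivial cycles, under hypotheses at $p$. Besser, M\"uller and Srinivasan \cite{BMS} used Besser's log functions to define heights of points. We do not know of an earlier $p$-adic valued Riemann-Roch theorem beyond line bundles on surfaces.

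Coleman functions do not suffice for a general theory. For instance $\O(1)$ on $\PP^1$ has no log function in the sense of \cite{Bes05}, because $\Aff^2-\{0\}$ has no non-trivial unipotent connections. We therefore go back to the source of Vologodsky's integration \cite{Vol03}, which is a splitting of the weight filtration, and extend this splitting to all Nori motives. It identifies the de Rham complex with its cohomology, compatibly with products and correspondences. This use of weights is familiar from formality theorems \cite{CH20,PZ}. The result is a cohomology theory, for arbitrary reduction, modeled on Besser's finite polynomial cohomology \cite{Bes00}. A Green current is then a homotopy, in this theory, from a cycle to a curvature form. This way of defining Green currents is borrowed from the archimedean theories of \cite{BKK07,HS05,BT15,HoS15}.

The central local result is Theorem~\ref{volume}. Faltings's volume is governed by a rule for adding a point to a divisor. We replace it by a rule for restricting to a smooth hypersurface, in the manner of Bismut and Lebeau \cite{BiL91}, and prove that exactly one metric on direct images obeys it. No constant is left undetermined. Uniqueness is proved with algebraic cobordism, by a variant of Hirzebruch's use of the virtual Todd genus. Existence rests on a functorial Riemann-Roch isomorphism. Such isomorphisms go back to Deligne \cite{Del87} and Franke \cite{Fra}, and a very general one for the determinant of cohomology is in \cite{EF}. We prove the version we need in Appendix~\ref{sec:app}. For the axiomatic approach to analytic torsion over $\mathbb{C}$, based on all closed immersions, see \cite{BFL14}. With the local theory in place the global proofs are short.

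Some things are not done here. The splitting of the weight filtration is canonical on motives that satisfy the monodromy-weight conjecture, and on any others it is a choice. We identify our Green currents with Coleman functions only for Besser's Green function on a curve. Finally, our volume is characterized by axioms, and we have no spectral definition of it.

\section{Review of motivic cohomology}\label{sec:review}

We need to keep track of rational equivalences between cycles, so we replace groups by groupoids. A \emph{Picard groupoid} is an object of the derived $\infty$-category of $\Q$-vector spaces with cohomology only in degrees $0$ and $-1$. These two groups are written $\pi_0$ and $\pi_1$. Concretely, a complex $d:A\to B$ is the groupoid with object set $B$ in which an arrow $b\to b'$ is an $a\in A$ with $da=b'-b$. We write $\tau$ for the truncation of a complex to degrees $-1$ and $0$. It is lax symmetric monoidal. A \emph{ring groupoid} is a graded commutative algebra in Picard groupoids. The same terms are used over any field of characteristic $0$.

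A linear map from a vector space $V$ to a Picard groupoid is given by choosing an object for each element of a basis. A homomorphism from $\Sym V$ to a ring groupoid is the same as a linear map from $V$. In particular polynomials can be evaluated on objects, and polynomial identities give canonical isomorphisms, which homomorphisms preserve. Power series are evaluated degree by degree.

\emph{Regular schemes} are assumed finite dimensional and quasi-projective over a noetherian affine scheme. A base change is \emph{transversal} if it is Tor-independent and all four schemes are regular. For $X$ regular and $Z\subset X$ closed put
\[
 \bC^n_Z(X)=\tau\bigl(R\Gamma_Z(X,\Q(n))[2n]\bigr),\qquad \bC_Z(X)=\bigoplus_{n\ge0}\bC^n_Z(X)\;,
\]
where we use Beilinson motivic cohomology \cite[\S14]{CD19}. Let $\bK_Z(X)$ be the truncation of the rational $K$-theory of perfect complexes supported on $Z$. We omit $Z$ when $Z=X$, and we write $f_!$ for the direct image in $K$-theory. We use the following facts from \cite[\S\S13--15]{CD19} and \cite{Deg18,DJK21}.

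\begin{enumerate}
\item[(M1)] $\bC(X)$ is a ring groupoid, contravariant in $X$, and there are products with supports. Pullback to a torsor under a vector bundle is an equivalence. The Chern character is an equivalence $\ch:\bK_Z(X)\to\bC_Z(X)$ compatible with products and pullbacks. It identifies $\pi_j\bC^n(X)$ with the Adams eigenspace $K_j(X)^{(n)}$. Thus $\pi_0\bC^n(X)=\CH^n(X)_\Q$.
\item[(M2)] If $Z$ has codimension $n$, then $\bC_Z^n(X)$ is the discrete group of $\Q$-cycles of codimension $n$ supported on $Z$. The groupoid $\bC^1(X)$ is that of $\Q$-line bundles, and $\ch_1$ is the determinant. We write $c_1(L)$ for the object given by a line bundle $L$.
\item[(M3)] A projective morphism $f:X\to S$ of regular schemes, of relative dimension $e$, gives maps $f_*:\bC^{n+e}(X)\to\bC^n(S)$. They satisfy the projection formula and are compatible with composition and transversal base change. For a closed immersion $i:Y\to X$ and $Z\subset Y$, the map $i_*:\bC_Z(Y)\to\bC_Z(X)$ is an equivalence.
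\item[(M4)] For $X$ smooth and projective over a field, the cohomological motive $M(X)$ is a commutative algebra in geometric motives, and the objects of $\bC^n(X)$ are the morphisms $\Q\to M(X)(n)[2n]$. Products, pullbacks and direct images are induced by morphisms of motives.
\end{enumerate}

The compatibilities in (M3) are usually stated in the homotopy category, but they hold by canonical coherent isomorphisms. Indeed, $f_*$ is induced by the purity isomorphism $\Q(e)[2e]\to f^!\Q$. The space of such morphisms is discrete, since $K_j(X)^{(0)}=0$ for $j>0$.

We write $T_f\in\bK(X)$ for the dual of the cotangent complex of $f$. The Todd class $\Td(\xi)$ is the usual power series evaluated on the objects $\ch_n(\xi)$. For a line bundle there is a unique natural isomorphism $\ch(L)\isom e^{c_1(L)}$ (Lemma~\ref{rigid}).

\section{Splitting the weight filtration}\label{sec:split}

Until the end of Section~\ref{sec:compare}, $K$ is a finite extension of $\Q_p$ with a fixed branch $\log:K^\times\to K$. A \emph{variety} is a smooth projective equidimensional $K$-scheme.

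Let $\M$ be the Tannakian category of Nori motives over $K$ with rational coefficients. Its objects have an exact weight filtration $W_\bullet$ compatible with tensor products, and pure objects are semisimple \cite[Chapters 9 and 10]{HMS17}. There is an exact symmetric monoidal $\infty$-functor $R$ from geometric motives to $D^b(\M)$ such that $H^i(RM(X))$ is the Nori motive $H^i(X)$, and similarly for pairs \cite{ChG17,Tub}. The $p$-adic realization of a Nori motive is potentially semistable \cite[\S4]{DN18}. Hence Fontaine's functor gives a fiber functor $\DR$ from $\M$ to $K$-vector spaces, with an exact tensor filtration $F^\bullet$. It takes $H^i(X)$ to $\hdr^i(X/K)$ with its Hodge filtration. The branch of the logarithm identifies $\DR(M)\otimes\bar K$ with the Weil-Deligne representation of $M$.

Let $\M'\subset\M$ consist of those $M$ for which each $\operatorname{gr}^W_iM$ satisfies the monodromy-weight conjecture. This means that the Frobenius eigenvalues are Weil numbers and that $N^j$ maps Frobenius weight $i+j$ isomorphically onto Frobenius weight $i-j$. Since pure motives are semisimple, $\M'$ is a Tannakian subcategory closed under subquotients. It contains every motive whose graded pieces come from abelian varieties or from varieties with good reduction.

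On $\M'$ the filtration $W_\bullet\DR$ has a \emph{canonical splitting}. This is due to Betts and Litt \cite[\S2]{BeL23}, following \cite{Vol03}. The splitting is functorial, compatible with tensor products and unchanged by finite extensions of $K$. It commutes with Frobenius, and with respect to it $N$ has no component of degree $-1$. Being canonical, it descends from $\bar K$ to $K$.

\begin{proposition}\label{splitting}
The filtration $W_\bullet$ on $\DR$ has a tensor splitting that agrees with the canonical one on $\M'$. The filtration $F^\bullet$ also has a tensor splitting.
\end{proposition}
\begin{proof}
Over a field of characteristic $0$, an exact tensor filtration of a fiber functor has a tensor splitting. The splittings form a torsor under the group of filtered tensor automorphisms that act trivially on the associated graded \cite[\S4]{Zie15}. Let $U$ and $U'$ be these groups for $W_\bullet$ on $\M$ and on $\M'$. It remains to see that $U(K)\to U'(K)$ is onto. Pure motives being semisimple, $U$ and $U'$ are the unipotent radicals of the two Tannakian groups. The group of $\M'$ is a quotient of that of $\M$, so $U\to U'$ is surjective. By linear compactness so is the map of Lie algebras, and the exponential identifies these with the groups of $K$-points.
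\end{proof}

We fix such a splitting of $W_\bullet$. It is a cocharacter of the Tannakian group. A finite extension of $K$ replaces this group by a subgroup of finite index \cite[\S9.1]{HMS17}, which contains every cocharacter. So the splitting extends uniquely to all finite extensions of $K$.

For a geometric motive $M$ put $\Gamma(M)=\DR(RM)$ and $F^a\Gamma(M)=(F^a\DR)(RM)$. Let $H(M)$ be the cohomology of $\Gamma(M)$, regarded as a complex with zero differential. By exactness $H^i(F^a\Gamma(M))=F^aH^i(M)$. Call $M$ \emph{pure} if $H^i(RM)$ has weight $i$ for all $i$. The motives $M(X)(n)[2n]$ are pure.

\begin{corollary}\label{formal}
On pure motives the splitting gives an isomorphism $\Gamma\isom H$ of symmetric monoidal $\infty$-functors.
\end{corollary}
\begin{proof}
The splitting lifts $\Gamma$ to a symmetric monoidal functor to complexes graded by weight. If $M$ is pure, the part of weight $w$ has cohomology only in degree $w$. Mapping spaces between graded complexes with this property are discrete. Taking cohomology is therefore a symmetric monoidal equivalence from them to graded vector spaces.
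\end{proof}

For $M$ pure and a graded subspace $B\subset H(M)$ we can now form the homotopy fiber product
\begin{equation}\label{Ddef}
 D(M,B)=F^0\Gamma(M)\times_{\Gamma(M)}B\;.
\end{equation}
A morphism of pairs $(M,B)\to(M',B')$ is a morphism of motives that carries $B$ into $B'$. With the evident tensor product of pairs, whose unit is $(\Q,K)$, the functor $D$ is lax symmetric monoidal.

\section{Green currents and metrized bundles over the $p$-adics}\label{sec:green}

Let $X$ be a variety of dimension $d$. Write $\Gamma(X)$ and $H(X)=\bigoplus H^i$ for $\Gamma(M(X))$ and $H(M(X))$.

\begin{definition}
A \emph{conjugate system} on $X$ is a family of graded subspaces $\Fb^n\subset H(X)$, $n\ge0$, such that $\Fb^m\Fb^n\subset\Fb^{m+n}$ and $\Fb^n$ contains the classes of cycles of codimension $n$. It is \emph{minimal} if these classes span $\Fb^n$. It is \emph{opposite} if it is a decreasing filtration with $H^w=F^aH^w\oplus\Fb^{w+1-a}H^w$ for $0\le a\le w+1$.
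\end{definition}

Opposite systems exist. If $\DR=\bigoplus\DR^a$ is a tensor splitting of $F^\bullet$, take $\Fb^bH^w=\bigoplus_{a\le w-b}\DR^a(H^w(X))$. On a geometrically connected curve an opposite system is the same as an isotropic complement $W$ to $\Omega^1(X)$ in $H^1$, by $\Fb^1=W\oplus H^2$. This is the choice made in \cite{Bes05}.

Given a conjugate system, the complexes $D^{a,b}=F^a\Gamma(X)\times_{\Gamma(X)}\Fb^b$ form a bigraded commutative algebra. There are exact sequences
\begin{equation}\label{les}
 0\to H^{i-1}/(F^aH^{i-1}+\Fb^bH^{i-1})\to H^i(D^{a,b})\to F^aH^i\cap\Fb^bH^i\to0\;.
\end{equation}
We define a $K$-linear ring groupoid $\bP(X)=\bigoplus_{n\ge0}\bP^n(X)$ by
\[
 \bP^n(X)=\tau(D^{n,n}[2n])=\tau D(M(X)(n)[2n],\Fb^n)\;.
\]
Its degree zero part is the discrete ring $\Fb^0H^0$. If $\Fb$ is opposite and $H^{n,n}=F^nH^{2n}\cap\Fb^nH^{2n}$, then \eqref{les} gives
\begin{equation}\label{piP}
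 \pi_0\bP^n(X)=H^{n,n},\qquad\pi_1\bP^n(X)=H^{n-1,n-1}\;,
\end{equation}
just as for real Deligne cohomology.

An object of $\bC^n(X)$ is a morphism of pairs $(\Q,K)\to(M(X)(n)[2n],\Fb^n)$. Applying $D$ and evaluating at $1$ gives a homomorphism of ring groupoids
\[
 r:\bC(X)\to\bP(X)\;.
\]
It commutes with those pullbacks and direct images that respect the conjugate systems. If a multiplicative family $\Fb$ fails to contain some algebraic classes, $r$ is still defined on the objects whose class it contains.

On $\Spec K$ we always use the minimal system. Then $\bP^n=0$ for $n\ge2$, while $\bP^1$ is connected with $\pi_1=K$.

\begin{lemma}\label{kummer}
With a suitable choice of sign in $\pi_1\bP^1(\Spec K)=K$, the map $\pi_1(r):K^\times\otimes\Q\to K$ is $\log$. Consequently, for a $K$-line $\Lambda$, isomorphisms $r(c_1(\Lambda))\to0$ correspond bijectively to log functions on $\Lambda$, that is, to maps $\log_\Lambda:\Lambda-\{0\}\to K$ with $\log_\Lambda(as)=\log a+\log_\Lambda s$.
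\end{lemma}
\begin{proof}
The morphism $\Q\to\Q(1)[1]$ given by $x\in K^\times$ realizes to the Kummer extension of $x$. Its image under $r$ is, up to sign, the difference between the lift of $1$ in $F^0$ and the lift of $1$ of weight $0$. The latter is the Frobenius invariant lift, and the difference is $\pm\log x$ by \cite[1.35]{Nek93}. Now view a nonzero $s\in\Lambda$ as an arrow $0\to c_1(\Lambda)$. To $\gamma:r(c_1(\Lambda))\to0$ attach the function $s\mapsto\gamma\circ r(s)\in K$. This is a map of $K$-torsors.
\end{proof}

The next definition plays the role of the choice of a K\"ahler form.

\begin{definition}
An \emph{Arakelov variety} is a variety $X$ with a conjugate system, a graded commutative $K$-algebra $\cH=\bigoplus_{n\ge0}\cH^n$ with finite dimensional pieces, and a homomorphism $h:\cH\to\bP(X)$ that is an isomorphism in degree $0$. The elements of $\cH$ are the \emph{curvature forms}. The structure is \emph{complete} if $\cH\to\pi_0\bP(X)$ is onto.

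A \emph{morphism} of Arakelov varieties is a morphism $\phi:Y\to X$ with $\phi^*\Fb^n\subset\Fb^n$, together with an algebra map $\phi^*:\cH_X\to\cH_Y$ and an isomorphism of homomorphisms $\phi^*h_X\isom h_Y\phi^*$. We give $\Spec K$ the complete structure $\cH=K$.
\end{definition}

\begin{proposition}\label{structures}
\begin{enumerate}
\item Every conjugate system is part of a complete Arakelov structure.
\item A geometrically connected variety with an opposite system has a \emph{canonical} structure, with $\cH^n=\Fb^nH^n\otimes\Omega^n(X)$ and with $\pi_0(h)$ the cup product. It is functorial for morphisms that respect $\Fb$. It is complete if $H^1$ generates the ring $H(X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1) let $V=\bigoplus_{n\ge1}\pi_0\bP^n(X)$, lift the identity of $V$ to a linear map $V\to\bP(X)$, and take $\cH=\bP^0(X)\otimes\Sym V$.

For (2) note that $D^{a,0}=F^a\Gamma(X)$ has no cohomology below degree $a$, and has $\Omega^a(X)$ in degree $a$. Applying $\tau^{\le a}$ in grading $a$ is a lax monoidal operation, so we get a homomorphism $\bigoplus_a\Omega^a(X)[-a]\to\bigoplus_aD^{a,0}$. Also $\bigoplus_b\Fb^bH^b[-b]$ is a subalgebra of $\bigoplus_bD^{0,b}=\bigoplus_b\Fb^b$. Take the tensor product of these two homomorphisms and keep the terms with $a=b$. Each step is functorial. If $H^1$ generates, the products of $n$ classes of type $(0,1)$ and $n$ classes of type $(1,0)$ span $H^{n,n}$.
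\end{proof}

\begin{definition}
A \emph{Green current} for $z\in\bC^n(X)$ is a pair $G=(\alpha,\gamma)$ consisting of $\alpha\in\cH^n$ and an isomorphism $\gamma:r(z)\to h(\alpha)$. We write $\hat z=(z,G)$ and call $\curv\hat z=\alpha$ the \emph{curvature}. The $\hat z$ are the objects of the ring groupoid
\[
 \widehat\bC(X)=\bC(X)\times_{\bP(X)}\cH\;.
\]
The Green currents for $0\in\bC^n(X)$ are called \emph{forms}. They make up a $K$-vector space $\cA^{n-1}(X)$, and $\cA(X)=\prod_n\cA^n(X)$ is an $\cH$-module.
\end{definition}

There is an exact sequence
\begin{equation}\label{forms}
 0\to\pi_1\bP^n(X)\to\cA^{n-1}(X)\xrightarrow{\curv}\cH^n\to\pi_0\bP^n(X)\;,
\end{equation}
in which $\curv$ plays the role of $\bar\partial\partial$. In particular each $\cA^n(X)$ is finite dimensional. On a complete Arakelov variety every $z$ has a Green current. Two Green currents for $z$ differ by a unique form $\eta$, and we write $\hat z+\eta$ for the result of adding it. An isomorphism $h(\alpha)\to h(\alpha')$ is the same as a form of curvature $\alpha'-\alpha$.

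For the canonical structure every $K$-point of $X$ is a morphism. By Lemma~\ref{kummer}, a Green current for $c_1(L)$ then gives a log function on the fiber of $L$ at each such point. Its curvature lies in $\Fb^1H^1\otimes\Omega^1(X)$, a subspace of the space of curvature forms of \cite[\S4]{Bes05}.

\begin{definition}
Let $X$ and $S$ be Arakelov varieties. Let $f:X\to S$ be a morphism of the underlying varieties, of relative dimension $e$, such that $f_*\Fb^{n+e}\subset\Fb^n$ for all $n$. An \emph{integration} for $f$ is a family of linear maps $f_*:\cH_X^{n+e}\to\cH^n_S$ with isomorphisms of linear maps $f_*h_X\isom h_Sf_*$.
\end{definition}

The condition on $\Fb$ holds if the system on $X$ is minimal, or if both systems come from one tensor splitting of $F^\bullet$, or if $S=\Spec K$ and the system on $X$ is opposite. An integration then exists whenever $S$ is complete, since it can be chosen on a basis. It induces maps $f_*:\widehat\bC(X)\to\widehat\bC(S)$ and $f_*:\cA(X)\to\cA(S)$. Two integrations differ by linear maps $\kappa:\cH_X^{n+e}\to\cA^{n-1}(S)$. For $S=\Spec K$ the integrations thus form a torsor under the dual of $\cH_X^{d+1}$. For the canonical structure there is only one.

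Let $i:Y\to X$ be a morphism of Arakelov varieties that embeds $Y$ as a smooth divisor, and suppose that $f$ and $fi$ have integrations. Let $y=c_1(\O(Y))$, which is $i_*1$ by (M2), and let $\hat y=(y,G_Y)$ have curvature $\beta$. For $\alpha\in\cH_X$ we define $\int_fG_Y\,\alpha\in\cA(S)$ to be the isomorphism
\[
 h((fi)_*i^*\alpha)\isom(fi)_*i^*h(\alpha)\isom f_*(r(y)h(\alpha))\xrightarrow{G_Y}f_*(h(\beta)h(\alpha))\isom h(f_*(\beta\alpha))\;.
\]
The second step is the projection formula for motives. The curvature of this form is $f_*(\beta\alpha)-(fi)_*i^*\alpha$, as in the Poincar\'e-Lelong formula.

\begin{lemma}\label{star}
Let $\hat z\in\widehat\bC(X)$ have curvature $\alpha$.
\begin{enumerate}
\item For any $\hat w$ and any form $\eta$ we have $(\hat w+\eta)\hat z=\hat w\hat z+\eta\alpha$.
\item Under the projection formula $f_*(yz)\isom(fi)_*i^*z$ we have
\[
 f_*(\hat y\hat z)=(fi)_*i^*\hat z+\int_fG_Y\,\alpha\;.
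\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\hat z=(z,\alpha,\gamma)$ and $\hat w=(w,\alpha',\gamma')$. The isomorphism belonging to $\hat w\hat z$ factors as
\[
 r(w)r(z)\xrightarrow{1\cdot\gamma}r(w)h(\alpha)\xrightarrow{\gamma'\cdot1}h(\alpha')h(\alpha)\;.
\]
Adding $\eta$ to $\hat w$ adds $\eta\alpha$ to the second arrow, which gives (1). For (2) take $\hat w=\hat y$ and apply $f_*$. The first arrow becomes $(fi)_*i^*\gamma$ and the second becomes $\int_fG_Y\,\alpha$.
\end{proof}

\begin{definition}
A \emph{metric} on an object $\xi$ of $\bK(X)$, for example on a vector bundle, is a Green current for each $\ch_n(\xi)$. We write $\bar\xi$ for the metrized object, and $\chh(\bar\xi)$ and $\Tdh(\bar\xi)$ for the resulting objects of $\widehat\bC(X)$.
\end{definition}

This is the part of a hermitian metric that is seen by arithmetic $K_0$. Metrics on two terms of a short exact sequence induce a metric on the third. A Green current for $c_1(L)$ gives a metric on the line bundle $L$, by $\chh(\bar L)=e^{\hat c_1(\bar L)}$. On $\Spec K$ a metric on $\xi$ is just a log function on $\det\xi$.

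\section{The Faltings volume on direct images}\label{sec:volume}

We use the following algebraic statement, proved in Appendix~\ref{sec:app}.

\begin{proposition}\label{rho}
For each morphism $f:X\to S$ of varieties there is an isomorphism
\[
 \rho_f:\ch(f_!\xi)\to f_*(\ch(\xi)\Td(T_f))
\]
of additive functors of $\xi\in\bK(X)$, with the following properties.
\begin{enumerate}
\item It is compatible with isomorphisms of $S$-schemes and with extensions of $K$, and $\rho_{\id}$ is the identity.
\item Let $i:Y\to X$ be a smooth divisor and $E$ a vector bundle on $X$. Put $y=c_1(\O(Y))$ and $z=\ch(E)\Td(T_f)(1-e^{-y})/y$. Then $\rho_f$ and $\rho_{fi}$ carry the isomorphism $f_!E-f_!E(-Y)\isom(fi)_!i^*E$ to the projection formula $f_*(yz)\isom(fi)_*i^*z$.
\item For a morphism of regular schemes that are flat and projective over the integers of a number field $F$, there is an isomorphism of the same shape whose base change to each $p$-adic completion $F_v$ is the one above.
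\end{enumerate}
\end{proposition}

Fix a complete Arakelov variety $S$. We consider data consisting of an Arakelov variety $X$, a morphism $f:X\to S$ with an integration, a metric on $T_f$, and a metrized vector bundle $\bar E$ on $X$.

\begin{theorem}\label{volume}
There is a unique rule that attaches to all such data a metric on $f_!E$, written $f_!\bar E$, and has the following properties.
\begin{enumerate}
\item The metric is invariant under isometries of $\bar E$. It is also invariant under morphisms $\phi:X'\to X$ of Arakelov varieties that are isomorphisms of $S$-schemes, when the metrics on $X'$ are pulled back from $X$ and the integration on $X$ is $\phi^*$ followed by the integration on $X'$.
\item Adding $\eta$ to $\chh(\bar E)$ adds $f_*(\eta\cdot\curv\Tdh(\bar T_f))$ to the metric. A change of metric on $T_f$ that adds $\theta$ to $\Tdh(\bar T_f)$ adds $f_*(\theta\cdot\curv\chh(\bar E))$. Adding $\kappa$ to the integration adds $\kappa(\curv(\chh(\bar E)\Tdh(\bar T_f)))$.
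\item If $0\to E'\to E\to E''\to0$ is exact and $E$ has the induced metric, then $f_!\bar E=f_!\bar E'+f_!\bar E''$.
\item Let $i:Y\to X$ and $\hat y=(y,G_Y)$ be as in Lemma~\ref{star}. Give $E(-Y)$ the metric $\chh(\bar E)e^{-\hat y}$, and give $T_{fi}\isom i^*(T_f-\O(Y))$ the induced metric. Then
\[
 f_!\bar E=f_!\bar E(-Y)+(fi)_!i^*\bar E+\int_fG_Y\,\curv\Bigl(\chh(\bar E)\,\Tdh(\bar T_f)\,\frac{1-e^{-\hat y}}{\hat y}\Bigr)\;.
\]
\item If $f$ and its integration are the identity and $T_f=0$ has the trivial metric, then $f_!\bar E=\bar E$.
\end{enumerate}
For this rule $\rho_f$ is an isomorphism $\chh(f_!\bar E)\to f_*(\chh(\bar E)\Tdh(\bar T_f))$ in $\widehat\bC(S)$.
\end{theorem}

For $S=\Spec K$ the theorem gives a log function on the determinant of cohomology $\lambda(E)=\det R\Gamma(X,E)$. We call it the \emph{Faltings volume}. Uniqueness depends on the next lemma.

\begin{lemma}\label{cobordism}
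Let $A$ be a $\Q$-vector space. Suppose that to each isomorphism class of pairs consisting of a variety $f:X\to S$ and a vector bundle $E$ on $X$ we are given an element $\epsilon(X,E)\in A$. Suppose that $\epsilon$ is additive in short exact sequences and that for every smooth divisor $Y\subset X$
\begin{equation}\label{divrel}
 \epsilon(X,E)-\epsilon(X,E(-Y))=\epsilon(Y,E|_Y)\;.
\end{equation}
If $\epsilon(S,E)=0$ for all vector bundles $E$ on $S$, then $\epsilon=0$.
\end{lemma}
\begin{proof}
We use three results on algebraic cobordism over a field of characteristic $0$. Let $X$ be a variety.
\begin{itemize}
\item[(a)] The group $\Omega_*(X)$ is generated by the varieties over $X$, with disjoint union as sum, subject to the relations
\[
 [M_\zeta]=[Y_1]+[Y_2]-[\PP(\O_C\oplus N_{C/Y_1})]\;.
\]
Here $M$ is a variety over $X\times\PP^1$ with smooth fiber $M_\zeta$ at $\zeta\in\PP^1(K)$, and $M_0=Y_1+Y_2$ is a sum of two smooth divisors that meet transversally in $C$ \cite[Theorem~1]{LP09}.
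\item[(b)] The ring $\LL=\Omega_*(\Spec K)\otimes\Q$ is a polynomial ring on any classes of dimensions $n=1,2,\dots$ whose additive Chern numbers $s_n$ are nonzero \cite[\S4.3]{LM07}.
\item[(c)] Let $\LL$ act on $\Q$ by $[Y]\mapsto\chi(\O_Y)$. Then $[\phi:Z\to X]\mapsto\phi_!\O_Z$ induces an isomorphism $\Omega_*(X)_\Q\otimes_\LL\Q\isom K_0(X)_\Q$ \cite[Theorem~1.2.18]{LM07}.
\end{itemize}

We do not use the hypothesis on $\epsilon(S,E)$ until the last line. Fix $(X,E)$, and for $\phi:Z\to X$ put $e(Z)=\epsilon(Z,\phi^*E)$. Let $Y\sim Y_1+Y_2$ be a linear equivalence of smooth divisors on a variety over $X$, with $Y_1$ and $Y_2$ transversal. Applying \eqref{divrel} to $Y$, to $Y_1$, to $Y_2$ and to $Y_1\cap Y_2\subset Y_2$ gives
\begin{equation}\label{virtual}
 e(Y)=e(Y_1)+e(Y_2)-e(Y_1\cap Y_2)\;.
\end{equation}
Taking divisors in $Z\times\PP^1$, we see that $e$ is additive on disjoint unions.

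Let $N$ be a line bundle on a variety $C$ over $X$, and let $P=\PP(\O\oplus N)$. In $\PP(\O\oplus N\oplus N^2)$, with coordinates $x_0,x_1,x_2$, the conic $x_0x_2=x_1^2$ is linearly equivalent to $\{x_0=0\}+\{x_2=0\}$. All three divisors are isomorphic to $P$ over $C$, and the last two meet in a copy of $C$. So \eqref{virtual} reads $e(P)=2e(P)-e(C)$, that is, $e(P)=e(C)$. By \eqref{virtual} and (a), $e$ now factors through $\Omega_*(X)$.

Let $Q_n\subset\PP^{n+1}$ be a smooth quadric and put $q_n=[Q_n]-2[\PP^n]+[\PP^{n-1}]$. Formula \eqref{virtual} on $Z\times\PP^{n+1}$ gives $e(q_n[Z])=0$. For $n\ge1$ we have
\[
 s_n(Q_n)-2s_n(\PP^n)=2(n+2-2^n)-2(n+1)=2-2^{n+1}\ne0\;.
\]
By (b), $\LL=\Q[q_1,q_2,\dots]$. Each $q_n$ has Euler characteristic $0$, so the $q_n$ generate the kernel of $\LL\to\Q$. By (c), \emph{$e(Z)$ is an additive function of $\phi_!\O_Z\in K_0(X)$.}

Applied to $(S,\O_S)$, this gives a homomorphism $\epsilon':K_0(S)\to A$ such that $\epsilon(X,\O_X)=\epsilon'(f_!\O_X)$ for all $X$. The function $\delta(X,E)=\epsilon(X,E)-\epsilon'(f_!E)$ is again additive and satisfies \eqref{divrel}, and $\delta(X,\O_X)=0$. By Bertini's theorem every line bundle is $\O(Y_1-Y_2)$ with $Y_1$ and $Y_2$ smooth. So $\delta$ vanishes on line bundles, by \eqref{divrel} and induction on $\dim X$.

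For a general $E$ we may assume that $X$ is connected. Let $\phi:Z\to X$ be the flag bundle of $E$. Since $\phi_!\O_Z=\O_X$, the statement in italics, applied to $\delta$, gives $\delta(X,E)=\delta(Z,\phi^*E)$. This is $0$ by additivity. Hence $\epsilon(X,E)=\epsilon'(f_!E)$ always, and taking $X=S$ shows that $\epsilon'=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{volume}]
For existence, transport the Green current of $f_*(\chh(\bar E)\Tdh(\bar T_f))$ to $\ch(f_!E)$ along $\rho_f$. Properties (1), (3) and (5) follow from additivity and Proposition~\ref{rho}(1). Property (2) follows from Lemma~\ref{star}(1) and the definition of $\kappa$. For (4) put $\hat z=\chh(\bar E)\Tdh(\bar T_f)(1-e^{-\hat y})/\hat y$. By the definition of the induced metrics,
\[
 \bigl(\chh(\bar E)-\chh(\bar E(-Y))\bigr)\Tdh(\bar T_f)\isom\hat y\hat z,\qquad \chh(i^*\bar E)\Tdh(\bar T_{fi})\isom i^*\hat z\;.
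\]
These isomorphisms come from polynomial identities, so they lift the corresponding ones in $\bC$. Now apply Proposition~\ref{rho}(2) and Lemma~\ref{star}(2).

For uniqueness, let $\epsilon\in\cA(S)$ be the difference of two rules. We claim that it depends only on the underlying $f:X\to S$ and $E$. Give $X$ a universal structure as follows. The conjugate system is minimal, and $\cH$ is the polynomial algebra over $\bP^0(X)$ on symbols $a_n$ and $b_n$ of degree $n\ge1$, with $h(a_n)=r(\ch_nE)$ and $h(b_n)=r(\ch_nT_f)$. In this structure $E$ and $T_f$ have tautological metrics. In any other structure, a pair of metrics on $E$ and $T_f$ defines a morphism to the universal one, along which the tautological metrics pull back to the given ones. By (1), $\epsilon$ equals its value on the universal structure for some integration. By (2) that value does not depend on the integration. This proves the claim.

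By (3), $\epsilon(X,E)$ is additive. Given a smooth divisor $Y\subset X$, use minimal conjugate systems, give $X$ a complete structure, and put $\cH_Y=\bP^0(Y)\otimes_{\bP^0(X)}\cH_X$. Then $Y\to X$ is a morphism, and all the Green currents and integrations needed in (4) exist. So $\epsilon$ satisfies \eqref{divrel}. By (5) and the completeness of $S$ we have $\epsilon(S,E)=0$ for every $E$. Lemma~\ref{cobordism} gives $\epsilon=0$.
\end{proof}

\section{Relations with the theories of \nekovar\ and Besser}\label{sec:compare}

Let $X$ be an Arakelov variety of dimension $d$, with an integration for $f:X\to\Spec K$. Let $Z$ and $Z'$ be cycles of codimensions $n$ and $d+1-n$ with disjoint supports, each with a Green current. The product $ZZ'$ has empty support, so the $\Q$-line $f_*(ZZ')$ has a canonical generator. It also carries the log function of $f_*(\hat Z\hat Z')$.

\begin{definition}\label{localpair}
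The \emph{local pairing} $\langle\hat Z,\hat Z'\rangle\in K$ is the log of this generator.
\end{definition}

The pairing is symmetric. Suppose that $\Fb$ is opposite and that $Z$ and $Z'$ are homologically trivial. By \eqref{piP} they have Green currents of curvature $0$. By Lemma~\ref{star}(1) the pairing does not depend on which such currents we take, and we write it $\pair{Z,Z'}$. Put $V=H^{2n-1}(X)(n)$ and $W=\Fb^nH^{2n-1}$, so that $\DR(V)=F^0\oplus W$.

\begin{proposition}\label{nekovar}
Suppose that $V$ lies in $\M'$ and has semistable $p$-adic realization. Let $t:K\to\Q_p$ be $\Q_p$-linear. Then, up to a sign depending only on conventions, $t(\pair{Z,Z'})$ is \nekovar's local height pairing for the character $t\circ\log$ and the subspace $W$.
\end{proposition}
\begin{proof}
Let $M=M(X)(n)[2n]$. The cycles give morphisms $u:\Q\to M$ and $u':M\to\Q(1)[2]$, both zero on cohomology. Disjointness gives a null-homotopy of $u'u$. This is a lift $\tilde u$ of $u$ to the fiber $M'$ of $u'$. Let $M''$ be the cone of $\tilde u$, and put $E_2=H^{-1}(RM')$ and $E=H^{-1}(RM'')$. We have extensions
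\[
 0\to\Q(1)\to E_2\to V\to0,\qquad0\to E_2\to E\to\Q\to0\;.
\]
The map $u$ factors through cohomology with supports in $|Z|$, and $u'$ through the cohomology of $|Z'|$. So $E$ is obtained from $H^{2n-1}(X-|Z|,|Z'|)(n)$ by pullback along $Z$ and pushout along $Z'$. It is therefore the mixed extension used by \nekovar.

Let $e_F\in F^0\DR(E)$ be a lift of $1$, and let $e_0$ be the lift of weight $0$. Let $\tilde W\subset\DR(E_2)$ be the lift of $W$ of weight $-1$. The inclusion of $\Q(1)$ identifies $\DR(E_2)/(F^0+\tilde W)$ with $K$. Let $w:\DR(E_2)\to K$ be the projection. We claim that
\begin{equation}\label{biext}
 \pair{Z,Z'}=\pm w(e_F-e_0)\;.
\end{equation}
Formula \eqref{Ddef} defines an exact functor on triples consisting of a motive $M$, a complex $B$ graded by weight, and a graded map $B\to\Gamma(M)$. Form the fiber and the cone among such triples, starting from $(\Q,K)\to(M,\Fb^n)\to(\Q(1)[2],0)$. The image of $H^{-1}(B)$ is then $\tilde W$ for $M'$, and $\tilde W\oplus Ke_0$ for $M''$. As in \eqref{les} we get an injection
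\[
 K=\DR(E_2)/(F^0+\tilde W)\hookrightarrow H^0D(M')\;,
\]
and it is the boundary map of the triangle $D(M')\to D(M)\to K[1]$.

We compute the class of $\tilde u(1)$ in two ways. The number $\pair{Z,Z'}$ is the difference of two null-homotopies of $u'u(1)$, one given by disjointness and one by the Green current of $Z$. So the class is $\pm\pair{Z,Z'}$. On the other hand, $e_F$ and $e_0$ are null-homotopies of the components of $\tilde u(1)$ in $F^0\Gamma(M')$ and in $B$. So the class is also $\pm w(e_F-e_0)$. This proves \eqref{biext}.

\nekovar's pairing is described as follows (\cite[\S\S3 and 7]{Nek93}, recalled in \cite[\S2]{Bes22}). One has $H^1_{\mathrm{st}}(K,E_2)=\Q_p\oplus\DR(E_2)/F^0$. One applies $-t\circ w$ to the second component of the class of $E$, where $w$ is now formed with the unique $(\varphi,N)$-equivariant splitting of $E_2$. Since $E$ lies in $\M'$, our splitting is the canonical one. It commutes with $\varphi$, and $N$ has no component of degree $-1$. So the two maps $w$ agree, $\varphi e_0=e_0$, and $Ne_0$ has weight $-2$. Computed with the lift $e_0$, the class of $E$ therefore has components $Ne_0$ and $e_F-e_0$, up to sign.
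\end{proof}

Now let $X$ be a geometrically connected curve of genus $g\ge1$, with the opposite system given by an isotropic $W$. Our constructions commute with finite extensions of $K$, and we make such extensions freely. We may thus assume semistable reduction. In that case Besser \cite[\S\S2--4]{Bes22} shows that \nekovar's local pairing is $t$ applied to the pairing of Coleman and Gross. As $t$ is arbitrary, $\pair{Z,Z'}$ is the Coleman-Gross pairing up to a fixed sign. The sign is $+$, because Lemma~\ref{star}(2) gives $\pair{\Div\phi,Z'}=\log\phi(Z')$ for a rational function $\phi$.

Choose a basis $\omega_i$ of $\Omega^1(X)$ and the dual basis $\bar\omega_i$ of $W$. Following \cite[Definition~5.1]{Bes05} put
\[
 \mu=\frac1g\sum_i\bar\omega_i\otimes\omega_i,\qquad
 \Phi=\pi_1^*\mu+\pi_2^*\mu-\sum_i(\pi_1^*\bar\omega_i\otimes\pi_2^*\omega_i+\pi_2^*\bar\omega_i\otimes\pi_1^*\omega_i)\;.
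\]
These are curvature forms for the canonical structures on $X$ and on $X\times X$. Let $G(P,Q)$ be any of Besser's Green functions for $W$ that is defined over $K$ \cite[Theorem~5.10]{Bes05}.

\begin{theorem}\label{curves}
Give $X$ the Arakelov structure in which $\cH$ is the polynomial ring $K[\mu]$, mapping to $\bP(X)$ through the canonical structure.
\begin{enumerate}
\item Restriction to points identifies the Green currents for $c_1(L)$ with the admissible log functions on $L$ in the sense of \cite{Bes05}.
\item There is exactly one integration for which $\langle\hat P,\hat Q\rangle=G(P,Q)$ for all geometric points $P\ne Q$. Here $\hat P$ is $\O(P)$ with $\log(1)=G(P,\cdot)$.
\item With this integration and Besser's log function on $T_X$, the Faltings volume on line bundles satisfies the conditions of \cite[Proposition~6.1]{Bes05}.
\end{enumerate}
\end{theorem}
\begin{proof}
Give $X\times X$ the product filtration and the canonical structure. The cup product of $\Phi$ is the class of the diagonal $\Delta$ \cite[Lemma~5.2]{Bes05}. So this class lies in $\Fb^1$, which is all we need about algebraic classes. By \eqref{piP}, $\Delta$ has a Green current of curvature $\Phi$, unique up to a constant. Restricting it to points gives a log function on each fiber of $\O(\Delta)$. Exchanging the factors changes the current by a constant $c$ with $2c=0$, so this log function is symmetric. Its difference with Besser's log function on $\O(\Delta)$ is a symmetric function $\delta$ on all of $(X\times X)(\bar K)$. We show that $\delta$ is constant.

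On $P\times X$ our current has curvature $\mu$, so the induced current on $\O(P-Q)$ has curvature $0$. Let $s$ be a rational section of this bundle, and let $x,x'$ lie outside its divisor. By Lemma~\ref{star}(2), $\log s(x)-\log s(x')$ is the Coleman-Gross pairing of $\Div s$ with $x-x'$. The same holds for Besser's log function \cite[Theorem~7.3]{Bes05}. As $s$ is arbitrary, $\delta(P,x)-\delta(Q,x)$ is independent of $x$. By symmetry $\delta(P,x)=u(P)+u(x)$ for some function $u$.

Choose an isomorphism $\O(-\Delta)|_\Delta\isom\O(\sum n_jP_j)$, where $\sum n_j=2g-2$. For Besser's log functions it is an isometry up to a constant \cite[Theorem~5.10]{Bes05}. The same is true for ours, because both sides have curvature $(2g-2)\mu$. Hence $-2u$ and $(2g-2)u$ differ by a constant, and $u$ is constant. We adjust the current by a constant so that $\delta=0$.

A Green current for $c_1(L)$ must have curvature $\deg(L)\mu$. By \eqref{forms} these currents form a torsor under the constants, as do the admissible log functions. For $L=\O(\sum n_jP_j)$ the current $\sum n_j\hat P_j$ gives an admissible log function. This proves (1).

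By Lemma~\ref{star}(2), $\langle\hat P,\hat Q\rangle=G(Q,P)+\int_fG_P\,\mu$, where $G_P$ is the Green current of $\hat P$. By symmetry the last term is independent of $P$, so it lies in $K$. Changing the integration adds to it the arbitrary constant $\kappa(\mu^2)$. This proves (2), the normalization being $\int_fG_P\,\mu=0$.

Besser's conditions are invariance under isometries, a rule for scaling, and the rule that $\lambda(L)\isom\lambda(L(-P))\otimes L|_P$ is an isometry. The first is Theorem~\ref{volume}(1). By Theorem~\ref{volume}(2), adding $c$ to the log function on $L$ adds $c(\deg L+1-g)$ to the volume, which is the second. For the third, use Theorem~\ref{volume}(4) with $Y=P$. The integral there is a multiple of $\int_fG_P\,\mu=0$. The metric on $T_P=0$ is trivial, because $T_X|_P$ and $\O(P)|_P$ are both the fiber of $\O(\Delta)$ at $(P,P)$. We conclude by Theorem~\ref{volume}(5).
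\end{proof}

\section{The intersection product}\label{sec:global}

We use the global setup of \cite[\S9]{Bes05}. Let $F$ be a number field and $\ell:\mathbb{A}_F^\times/F^\times\to\Q_p$ a continuous homomorphism. For each $v|p$ we are given a factorization $\ell_v=t_v\circ\log_v$, where $\log_v$ is a branch of the logarithm and $t_v:F_v\to\Q_p$ is $\Q_p$-linear. We fix a splitting as in Proposition~\ref{splitting} over each of these $F_v$.

An \emph{arithmetic variety} is a regular equidimensional scheme $\XX$, flat and projective over $\O_F$, with a complete Arakelov structure on $X_v=\XX\otimes F_v$ for each $v|p$. Such structures exist by Proposition~\ref{structures}. A metric on an object of $\bK(\XX)$ is a metric on each of its restrictions to the $X_v$. By completeness every object has a metric.

\begin{definition}
The \emph{$p$-adic arithmetic Chow ring} of $\XX$ is
\[
 \CHh^*(\XX)=\pi_0\Bigl(\bC(\XX)\times_{\prod_{v|p}\bP(X_v)}\prod_{v|p}\cH_v\Bigr)\;.
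\]
\end{definition}

This is a graded commutative $\Q$-algebra, contravariant for morphisms that are morphisms of Arakelov varieties at each $v|p$. Its elements are represented by cycles together with a Green current at each $v|p$. A metrized object $\bar\xi$ has classes $\chh(\bar\xi)$ and $\Tdh(\bar\xi)$ in it. The homotopy sequence of the projection to $\bC(\XX)$ is the analogue of the exact sequence of Gillet and Soul\'e:
\[
 K_1(\XX)^{(n)}\to\bigoplus_{v|p}\cA^{n-1}(X_v)\to\CHh^n(\XX)\to\CH^n(\XX)_\Q\to0\;.
\]
A morphism $f:\XX\to\cS$ with an integration at each $v|p$ induces a direct image $f_*:\CHh^*(\XX)\to\CHh^*(\cS)$.

By Lemma~\ref{kummer}, $\CHh^1(\Spec\O_F)$ classifies $\Q$-line bundles $\Lambda$ with a log function at each $v|p$. These have Besser's degree
\begin{equation}\label{degree}
 \deg\Lambda=\sum_{v|p}t_v(\log_{\Lambda_v}s)+\sum_{v\nmid p}\ord_v(s)\,\ell_v(\pi_v)\in\Q_p\;,
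\end{equation}
where $s$ is a generic generator and $\pi_v$ is a uniformizer at the finite place $v$. It is independent of $s$ because $\ell$ vanishes on $F^\times$. Suppose that $f:\XX\to\Spec\O_F$ has relative dimension $d$ and is given integrations. We write $\deg$ also for $\deg\circ f_*:\CHh^{d+1}(\XX)\to\Q_p$.

\begin{proposition}\label{localglobal}
Let $Z$ and $Z'$ be cycles on $\XX$ of codimensions $n$ and $d+1-n$, with Green currents, whose generic fibers have disjoint supports. Then
\[
 \deg(\hat Z\hat Z')=\sum_{v|p}t_v\bigl(\langle\hat Z_v,\hat Z'_v\rangle\bigr)+\sum_{v\nmid p}\ell_v(\pi_v)\,(Z,Z')_v\;,
\]
where $(Z,Z')_v$ is the usual intersection number at $v$.
\end{proposition}
\begin{proof}
The product $ZZ'$ is supported over a finite set of primes. By (M2) its direct image is a divisor on $\Spec\O_F$. This divisor is $\sum_v(Z,Z')_v\,[v]$, because $\ch$ identifies the product with supports with the derived tensor product. Compute \eqref{degree} with the canonical section of this divisor. At $v|p$ that section is the generator of Definition~\ref{localpair}.
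\end{proof}

\section{The Riemann-Roch theorem}\label{sec:RR}

\begin{theorem}\label{GRR}
Let $f:\XX\to\cS$ be any $\O_F$-morphism between arithmetic varieties, with an integration at each $v|p$ and a metric on $T_f$. Let $\bar E$ be a metrized vector bundle on $\XX$, and give $f_!E=Rf_*E$ the metrics of Theorem~\ref{volume}. Then in every degree of $\CHh^*(\cS)$ we have
\[
 \chh(f_!\bar E)=f_*\bigl(\chh(\bar E)\,\Tdh(\bar T_f)\bigr)\;.
\]
\end{theorem}
\begin{proof}
Proposition~\ref{rho}(3) gives an isomorphism $\ch(f_!E)\to f_*(\ch(E)\Td(T_f))$ in $\bC(\cS)$ that restricts to $\rho_{f_v}$ at each $v|p$. By Theorem~\ref{volume}, each $\rho_{f_v}$ matches the Green currents of the two sides. So the two sides are isomorphic objects of the groupoid that defines $\CHh^*(\cS)$.
\end{proof}

For $\cS=\Spec\O_F$ put $\chi(\bar E)=\deg\lambda(E)$, where $\lambda(E)=\det R\Gamma(\XX,E)$ has the Faltings volume at each $v|p$.

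\begin{corollary}\label{HRR}
On an arithmetic variety of relative dimension $d$ we have
\[
 \chi(\bar E)=\deg\Bigl(\bigl(\chh(\bar E)\,\Tdh(\bar T_{\XX/\O_F})\bigr)^{(d+1)}\Bigr)\quad\text{in }\Q_p\;.
\]
\end{corollary}

\begin{remark}
Let $\XX$ be an arithmetic surface with Besser's data $W_v$ and $G_v$, and use the structures of Theorem~\ref{curves}. By that theorem and Proposition~\ref{localglobal}, $\CHh^1(\XX)$ is his Arakelov Chow group tensored with $\Q$, the two intersection pairings agree, and $\chi$ is his Euler characteristic for one choice of the constant left free in \cite[Proposition~6.1]{Bes05}. Since $\det T_{\XX/\O_F}$ is dual to the dualizing sheaf, the corollary reads
\[
 \chi(\bar L)=\tfrac12\,\bar L\cdot(\bar L-\bar\omega_\XX)+\deg\Tdh(\bar T_{\XX/\O_F})^{(2)}\;.
\]
Subtracting the case $\bar L=\O_\XX$ gives \eqref{besserRR}.
\end{remark}

\begin{remark}
Suppose that the generic fiber of $\XX$ is an abelian variety or a product of curves of positive genus. Then the canonical structures of Proposition~\ref{structures} are complete and have unique integrations. So once the splittings of the weight and Hodge filtrations are fixed, the ring $\CHh^*(\XX)$ and its degree involve no further choices.
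\end{remark}

\appendix

\section{The Riemann-Roch isomorphism}\label{sec:app}

We prove Proposition~\ref{rho}. As in \cite{Fra,EF}, the plan is to follow Grothendieck's proof, using deformation to the normal cone for closed immersions. With rational coefficients most of the compatibilities follow from the finiteness of $K_1(\Z)$.

\begin{lemma}\label{rigid}
\begin{enumerate}
\item Consider data on a regular scheme $Y$ consisting of finitely many vector bundles with flags of subbundles, all of fixed ranks, and a morphism to a fixed projective space over $\Z$. A rule that attaches to such data an element of $\pi_1\bC(Y)$, compatibly with isomorphisms and pullbacks, is zero.
\item Let $a$ and $b$ attach to each vector bundle $N$ of a fixed rank on a regular scheme $Y$ an object of $\bC(Y)$, naturally with respect to isomorphisms and pullbacks. If $a(N)$ and $b(N)$ are always isomorphic, there is a unique natural isomorphism $a\to b$.
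\end{enumerate}
\end{lemma}
\begin{proof}
By Jouanolou's trick there is an affine scheme $\tilde Y$ that is a torsor under a vector bundle on $Y$. On $\tilde Y$ the data are pulled back from a product $P$ of flag varieties over $\Z$, and $K_1(P)_\Q=K_0(P)\otimes K_1(\Z)_\Q=0$. By (M1) this proves (1), and also uniqueness in (2).

On a Grassmannian over $\Z$ there is thus exactly one isomorphism $a\to b$ for the universal quotient bundle. A tuple $s$ of sections generating $N$ on $\tilde Y$ therefore gives an isomorphism $a(N)\to b(N)$. Adding zero sections to $s$ does not change it. If $s'$ is another tuple, homotopy invariance applied to $(s,xs')$ and $(xs,s')$, with $x$ the coordinate on $\Aff^1$, shows that $s$, $(s,s')$ and $s'$ give the same isomorphism. Two choices of $\tilde Y$ are compared on their fiber product. Being independent of choices, the isomorphism is natural.
\end{proof}

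\begin{lemma}\label{immersion}
Let $i:Y\to X$ be a closed immersion of regular schemes with normal bundle $N_i$, and let $Z\subset Y$ be closed. There is an isomorphism
\[
 \beta_i:\ch(i_!\xi)\to i_*(\ch(\xi)\Td(N_i)^{-1})
\]
of additive functors $\bK_Z(Y)\to\bC_Z(X)$, compatible with enlarging $Z$ and with transversal base change, that has the following properties.
\begin{enumerate}
\item If $k:Z\to Y$ is a closed immersion of regular schemes, then on $\bK(Z)$ the isomorphism $\beta_{ik}$ is the composite of $\beta_i$ and $\beta_k$.
\item Let $Y$ be a divisor, $L=\O(Y)$, $y=c_1(L)$, and let $E$ be a vector bundle on $X$. Then in $\bC(X)$ the isomorphism $\beta_i$ for $i^*E$ is the composite
\[
 \ch(i_!i^*E)\isom\ch(E)(1-e^{-y})\isom y\ch(E)\Td(L)^{-1}\isom i_*i^*(\ch(E)\Td(L)^{-1})\;.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $a_i=i_*^{-1}\circ\ch\circ\, i_!:\bK_Z(Y)\to\bC_Z(Y)$. We need an isomorphism $a_i(\xi)\isom\ch(\xi)\Td(N_i)^{-1}$. Suppose first that $i$ is the zero section of a vector bundle $N$. Then $\xi$ extends to $N$, and the projection formula gives $a_i(\xi)\isom\ch(\xi)a_i(\O_Y)$. The objects $a_i(\O_Y)$ and $\Td(N)^{-1}$ are isomorphic by the Riemann-Roch theorem for closed immersions \cite[\S4.2]{Deg18}. Lemma~\ref{rigid}(2) gives a natural isomorphism between them.

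In general let $\tilde\imath:Y\times\Aff^1\to D_Y(X)$ be the deformation to the normal bundle. Its transversal base changes to $1$ and $0$ are $i$ and the zero section of $N_i$. Pull $\xi$ back to $Y\times\Aff^1$. Restriction to $0$ is an equivalence $\bC_{Z\times\Aff^1}(Y\times\Aff^1)\to\bC_Z(Y)$, so the isomorphism at $0$ extends uniquely to $\tilde\imath$. Its restriction to $1$ defines $\beta_i$. All steps are compatible with supports and with transversal base change.

In (1) the two isomorphisms differ by a homomorphism $K_0(Z)\to\pi_1\bC_Z(X)\isom\pi_1\bC(Z)$, compatible with transversal base change. Using the immersions $Z\times\Aff^1\subset D_Z(Y)\subset D_Z(X)$ and homotopy invariance, we may replace $Z\subset Y\subset X$ by $Z\subset N_k\subset N_{ik}$. The difference at a vector bundle $E$ then depends naturally on $E$ and on the flag $N_k\subset N_{ik}$. It vanishes by Lemma~\ref{rigid}(1).

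In (2) the difference lies in $\pi_1\bC(X)$ and is compatible with transversal base change. The immersion $i$ is the transversal pullback of the zero section of $L$ along the canonical section of $\O(Y)$. So it suffices to treat that zero section, with the pullback of $E$ to the total space of $L$. By homotopy invariance the difference is then an element of $\pi_1\bC(X)$ that depends naturally on $(E,L)$. It vanishes by Lemma~\ref{rigid}(1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rho}]
Let $P=\prod_k\PP^{N_k}_\Z$, let $S$ be a regular scheme, and let $\pi:P_S\to S$ be the projection. Both $\ch(\pi_!\xi)$ and $\pi_*(\ch(\xi)\Td(T_\pi))$ are $\bK(S)$-linear in $\xi$. The module $\bK(P_S)$ is free on the bundles $\O(\mathbf a)$ with $0\le a_k\le N_k$. For $S=\Spec\Z$ the two sides are isomorphic on each $\O(\mathbf a)$ by the Hirzebruch-Riemann-Roch formula, and the isomorphism is unique. Pulling back to $S$ and extending linearly gives an isomorphism $\rho_P$ of the two functors, natural in $S$.

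Let $f=\pi j$, where $j:X\to P_S$ is a closed immersion and $X$ is regular. Then $T_f\isom j^*T_\pi-N_j$, and composing $\rho_P$ with $\beta_j$ gives
\[
 \rho(j):\ch(f_!\xi)\to f_*(\ch(\xi)\Td(T_f))\;.
\]
This is additive and compatible with transversal base change in $S$. By Lemma~\ref{immersion}(1), for a further closed immersion $i:Y\to X$,
\begin{equation}\label{trans}
 \rho(ji)\text{ is the composite of }\rho(j)\text{ and }\beta_i\;.
\end{equation}
Let $\iota:P\to P'$ be a closed immersion over $\Z$ between products of projective spaces. The difference of $\rho(\iota)$ and $\rho_P$ is a homomorphism $K_0(P_S)\to\pi_1\bC(S)$. For a vector bundle $V$ on $S$ it vanishes on $\pi^*V\otimes\O(\mathbf a)$, by Lemma~\ref{rigid}(1). So it is zero, and \eqref{trans} gives
\begin{equation}\label{segre}
 \rho(\iota j)=\rho(j)\;.
\end{equation}

Now let $X$ and $S$ be varieties over $K$. We use only immersions $j=(j_0,f)$ where $j_0:X\to P_K$ is a closed immersion. We show that $\rho(j)$ is independent of $j_0$. By \eqref{segre} it is enough to compare embeddings in single projective spaces.

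First let two embeddings be given by tuples $s$ and $s'$ of sections of the same line bundle $L$. By \eqref{segre} we may add zero sections. The tuple $(s,xs')$ gives a closed immersion over $S\times\Aff^1$. The resulting isomorphism is between objects pulled back from $S$, so by homotopy invariance it is the same at $x=0$ and $x=1$. Thus $s$ and $(s,s')$ give the same isomorphism, and by symmetry so does $s'$. Call it $\rho[L]$.

Applying \eqref{segre} to Veronese and Segre-Veronese embeddings shows that $\rho[L^m]=\rho[L]$, and that for very ample $A$ and $B$ the isomorphism $\rho[A^aB^b]$ is independent of $a,b\ge1$. Let $L$ and $L'$ be very ample. For large $n$ the bundles $A=L^nL'^{-1}$ and $B=L'^nL^{-1}$ are very ample, and $A^nB=L^{n^2-1}$ while $AB^n=L'^{n^2-1}$. Hence $\rho[L]=\rho[L']$. We define $\rho_f$ to be this common value.

Compatibility with isomorphisms and field extensions is now clear. For $f=\id$, the isomorphism $\rho((j_0,\id))$ is defined for any regular $S$ and any morphism $j_0:S\to\PP^N$. On a vector bundle $E$ it is an automorphism of $\ch(E)$ that depends naturally on $(E,j_0)$, so it is trivial by Lemma~\ref{rigid}(1). This proves (1). Property (2) follows from \eqref{trans} and Lemma~\ref{immersion}(2). For (3), choose a closed immersion $j_0$ in a projective space over $\O_F$ and take $\rho((j_0,f))$. The base change to $F_v$ is transversal.
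\end{proof}

\end{document}
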